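\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ci}{\mathbb{C}_{\infty}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

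\title{Coverings of Drinfeld modular curves and function fields of class number one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

It is not known whether there are infinitely many number fields of class
number one. Over a fixed finite field $\FF_q$, the corresponding problem is
to find infinitely many extensions $K$ of $\FF_q(t)$ in which the integral
closure of $\FF_q[t]$ is a principal ideal domain. For real quadratic
extensions this is the Gauss conjecture for function fields, which is open
(see \cite{AB}). For arbitrary extensions it is easy, since $t$ may be
chosen with as many poles as one likes. Lachaud and Vl\u{a}du\c{t}
\cite{LV} studied the intermediate case of geometric Galois extensions,
which we call the weak Gauss problem. They solved it for
$q=4,9,25,49,169$, and we know of no other value of $q$ for which it has
been solved. Their proof rests on a theorem of Ihara \cite{Ih}: a modular
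curve of full level over $\FF_{p^2}$ has no non-trivial unramified covering
in which all supersingular points split. In this paper the weak Gauss
problem is solved for every square $q$.

We first prove the analogue of Ihara's theorem for Drinfeld modular curves
(Theorem \ref{ihara}). The rationality and the number of the supersingular
points of these curves are well understood \cite{El}, \cite{Ge3},
\cite{Ta}, but their coverings do not seem to have been determined. The
plan is Ihara's: one lifts the covering, shows that the lift is compatible
with a Hecke correspondence, and applies the congruence subgroup theorem.
However, Ihara uses the simple connectedness of the upper half-plane, while
the Drinfeld half-plane has many \'etale coverings, tame and wild
\cite{Dr2}. The new step is to observe that the lifted covering is trivial
near a cusp, and to spread this trivialization over the whole half-plane
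by means of an $S$-arithmetic group.

In the second part we pass to class numbers, taking as in \cite{LV} the
supersingular points as places at infinity. For every square $q$ we obtain
an explicit infinite family of Galois extensions of $\FF_q(t)$ of class
number one, which are totally real and ramified at two places only
(Theorem \ref{gauss}). We deduce that every finite abelian group is the
class group of infinitely many totally real extensions of $\FF_q(t)$
(Theorem \ref{groups}). If $q$ is not a square, we do not solve the weak
Gauss problem, but we obtain infinitely many Galois extensions of class
number one with constant field $\FF_{q^2}$, and infinitely many geometric
Galois extensions of class number two (Theorem \ref{anyq}).

The last part describes a solvable tower in which every layer has class
number one.

\section{Preliminaries}

A covering of a scheme or of a rigid space is a finite \'etale morphism. It
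is split if each of its connected components has degree one over its image.

\subsection{Class groups and unramified extensions}

Let $\FF$ be a finite field and $K$ a finite separable extension of
$\FF(t)$. The infinite places of $K$ are the poles of $t$, and $\cO_K$ is
the integral closure of $\FF[t]$ in $K$. The class group of $K$ is
$\Pic(\cO_K)$ and the class number is its order. The extension is geometric
if the constant field of $K$ is $\FF$, and totally real if the place
$t=\infty$ splits completely. A totally real extension is geometric.

\begin{defn}
A finite separable extension $E/K$ is $\infty$-unramified if it is
unramified everywhere and every infinite place of $K$ splits completely in
$E$. The field $K$ is simply connected if it has no $\infty$-unramified
extension other than itself.
\end{defn}

By class field theory, $\Pic(\cO_K)$ is isomorphic to the Galois group of
the maximal abelian $\infty$-unramified extension of $K$ \cite{Ro}. In
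particular a simply connected field has class number one.

\begin{lem}
\label{descent}
Let $\FF(t)\subseteq K'\subseteq K$, with $K$ simply connected and $K/K'$
abelian.
\begin{description}
\item[(i)] If $K/K'$ is $\infty$-unramified, then
$\Pic(\cO_{K'})\simeq\Gal(K/K')$.
\item[(ii)] If $K/K'$ is quadratic and not $\infty$-unramified, then $K'$
is simply connected.
\end{description}
\end{lem}

\begin{proof}
If $E/K'$ is $\infty$-unramified, so is $EK/K$. Hence $E\subseteq K$, and
both statements follow.
\end{proof}

\subsection{Drinfeld modular curves}

Let $r$ be a power of a prime $p$, and put $A=\FF_r[T]$ and $F=\FF_r(T)$.
We write $\tau$ for the map $x\mapsto x^r$. Let $R$ be an $A$-algebra and
$\theta$ the image of $T$ in $R$. A Drinfeld module over $R$, always of
rank two, is given locally by
$$\phi_T=\theta+a_1\tau+a_2\tau^2,\qquad a_1\in R,\ a_2\in R^*,$$
and its invariant is $j=a_1^{r+1}/a_2$. By the degree of an isogeny we mean
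its degree in $\tau$. Let $N\in A$ be monic and non-constant. If $N$ is
invertible in $R$, a level structure is an isomorphism of $A$-module
schemes $\lambda:(A/N)^2\rightarrow\phi[N]$.

\begin{thm}
\label{moduli}
{\rm \cite[\S\S 5, 6, 9]{Dr1}; see also \cite{Le}, \cite{He}.}
The pairs $(\phi,\lambda)$ are classified by a smooth affine curve $\cY$
over $A[1/N]$, which is finite over the $j$-line. The normalization $\cX$
of the projective $j$-line in $\cY$ is smooth and projective over $A[1/N]$.
The group $\GL_2(A/N)$ permutes transitively the connected components of
each geometric fibre of $\cX$, and the stabilizer of a component is the
group of matrices with determinant in $\FF_r^*$.
\end{thm}

Some of these references assume that $N$ has two prime factors. The other
case follows by taking a quotient from a higher level, since the quotient
of a smooth curve over a regular base by a finite group is smooth
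\cite[Notes on Ch. 8 and 10]{KM}. For $b\in(A/N)^*$ we denote by
$\langle b\rangle$ the automorphism $(\phi,\lambda)\mapsto(\phi,b\lambda)$
of $\cX$.

Fix a monic irreducible $P\in A$ of degree $d$ which does not divide $N$.
Let $k$ be the quadratic extension of $A/P$ and $\bar k$ its algebraic
closure. Put $X=\cX\otimes\bar k$ and $Y=\cY\otimes\bar k$. Let $\Fr$ be
the Frobenius endomorphism of $X$ relative to $A/P$. On $Y(\bar k)$ it is
given by $(\phi,\lambda)\mapsto(\phi^{(d)},\tau^d\lambda)$, where
$\phi^{(d)}$ is obtained by raising the coefficients of $\phi$ to the power
$r^d$. It commutes with $\GL_2(A/N)$. We set
$$V=\langle P\rangle^{-1}\circ\Fr,\qquad \Phi=V\circ\Fr .$$
A point $(\phi,\lambda)$ of $Y(\bar k)$ is supersingular if
$\phi_P=b\tau^{2d}$ for some $b\in\bar k^*$. Supersingular invariants exist
for every $P$ \cite{Ge1}, so each component of $X$ contains a supersingular
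point.

\begin{lem}
\label{frob}
Let $(\phi,\lambda)\in Y(\bar k)$.
\begin{description}
\item[(i)] If $u:\phi\rightarrow\phi'$ is an isogeny of degree $d$ with
zero constant term, then $u=b\tau^d$ with $b\in\bar k^*$, and
$(\phi',u\lambda)=\Fr(\phi,\lambda)$ in $Y(\bar k)$.
\item[(ii)] If $(\phi,\lambda)$ is supersingular, then it is fixed by
$\Phi$.
\end{description}
\end{lem}

\begin{proof}
Let $b\tau^h$ be the lowest term of $u$, so that $0<h\leq d$. Comparing
lowest terms in $\phi'_Tu=u\phi_T$ gives $\theta^{r^h}=\theta$. As $\theta$
has degree $d$ over $\FF_r$, we get $h=d$. Then $b$ is an isomorphism from
$(\phi^{(d)},\tau^d\lambda)$ to $(\phi',u\lambda)$. Similarly, if
$\phi_P=b\tau^{2d}$, then $b$ is an isomorphism from $\Fr^2(\phi,\lambda)$
to $(\phi,\phi_P\lambda)=\langle P\rangle(\phi,\lambda)$.
\end{proof}

Since $\langle P\rangle$ has finite order, $\Phi$ is the Frobenius
endomorphism of a twisted form of $\cX\otimes k$. This is the twist used by
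Ihara for classical modular curves. By Lemma \ref{frob}, $\Phi$ preserves
each component of $X$.

\begin{defn}
We denote by $X_N$ a connected component of this twisted form.
\end{defn}

Thus $X_N$ is a smooth projective geometrically connected curve over $k$,
and all its supersingular points are rational.

\subsection{Uniformization}
\label{unif}

We refer to \cite[\S 6]{Dr1}, \cite{Ge2} and \cite[\S\S 1, 2]{GR} for the
following facts. Let $F_\infty=\FF_r((1/T))$, with $|T|=r$, and let $\Ci$
be the completion of its algebraic closure. On the Drinfeld half-plane
$\Omega=\Ci\setminus F_\infty$, write $|z|_i$ for the distance from $z$ to
$F_\infty$. For $c\in r^{\ZZ}$ the admissible open set
$$\Omega_c=\{z\in\Omega \mid |z|_i\geq c\}$$
is connected. For $c\leq 1$ the sets $D_c=\{z\in\Omega_c \mid |z|\leq 1/c\}$
are connected affinoids, and they form an increasing admissible cover of
$\Omega$ as $c$ tends to $0$.

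Let $\Gamma$ be the kernel of $\SL_2(A)\rightarrow\SL_2(A/N)$. For
$z\in\Omega$, the lattice $\Lambda_z=Az+A$ defines a Drinfeld module whose
$N$-torsion is $N^{-1}\Lambda_z/\Lambda_z$. Each $g\in\GL_2(A/N)$ gives a
level structure $v\mapsto N^{-1}vg\binom{z}{1}$ on it, where $v$ is a row
vector. This defines a morphism
$$f_g:\Omega\rightarrow(\cY\otimes\Ci)^{an}$$
which identifies $\Gamma\backslash\Omega$ with a connected component, and
every component is obtained in this way. Finally, for each
$\gamma\in\SL_2(A)$ there is a point of $\cX(\Ci)$, the cusp
$\gamma\infty$, every neighbourhood of which contains
$f_g(\gamma\Omega_c)$ for $c$ large enough.

\subsection{Congruence subgroups}

Put $B=A[1/P]$, and let $\Gamma_B$ be the kernel of
$\SL_2(B)\rightarrow\SL_2(B/NB)$. Put $\alpha=\diag(P,1)$ and
$\Gamma'=\alpha\Gamma\alpha^{-1}$. If $F_P$ is the completion of $F$ at
$P$, then $\Gamma_B$ is dense in $\SL_2(F_P)$, because it contains the
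elementary matrices with entries in $NB$. The groups $\Gamma$ and $\Gamma'$
are the stabilizers in $\Gamma_B$ of two adjacent vertices of the tree of
$\SL_2(F_P)$. Hence the following results apply.

\begin{thm}
\label{serre}
{\rm \cite[Ch. II, \S 1.4]{Se2}, \cite[Th. 2]{Se1}.}
\begin{description}
\item[(i)] The group $\Gamma_B$ is the amalgamated product
$\Gamma*_{\Gamma\cap\Gamma'}\Gamma'$.
\item[(ii)] Every subgroup of finite index of $\SL_2(B)$ contains the
kernel of reduction modulo some non-zero ideal of $B$.
\end{description}
\end{thm}

Write $e_{12}(x)$ and $e_{21}(x)$ for the elementary matrices, and let
$U=\{e_{12}(x)\mid x\in NA\}$. We need the following standard consequence
of (ii).

\begin{lem}
\label{unip}
A homomorphism $\rho$ from $\Gamma_B$ to a finite group, which is trivial
on $\gamma U\gamma^{-1}$ for all $\gamma\in\SL_2(A)$, is trivial.
\end{lem}

\begin{proof}
By Theorem \ref{serre}, $\rho$ factors through the image of $\Gamma_B$ in
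$\SL_2(R)$, where $R=A/N'$ for some multiple $N'$ of $N$ prime to $P$. This
image is contained in the kernel $J$ of $\SL_2(R)\rightarrow\SL_2(R/NR)$.
Since $\SL_2(A)$ maps onto $\SL_2(R)$, the images of the groups
$\gamma U\gamma^{-1}$ generate the normal closure $J'$ of $e_{12}(NR)$ in
$\SL_2(R)$. It is enough to show that $J'=J$, and for this we may assume
that $R$ is local. Note that $J'$ contains $e_{21}(NR)$. If $NR=R$ we are
done, as elementary matrices generate $\SL_2(R)$. Otherwise, every element
of $J$ is a product
$$e_{21}(x)\diag(b,b^{-1})\,e_{12}(y),\qquad x,\ y,\ b-1\in NR,$$
where $b$ is its upper left entry. The element
$e_{21}(-1)e_{12}(b-1)e_{21}(1)$ of $J'$ has upper left entry $b$. Hence
$\diag(b,b^{-1})\in J'$ for all $b\in 1+NR$, and $J'=J$.
\end{proof}

\section{Coverings of Drinfeld modular curves}

Let $W\simeq\bar k[[P]]$ be the completion of the strict henselization of
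$A$ at $P$, and $L$ its fraction field. In this section $\cX$ and $\cY$ are
considered as $W$-schemes, with special fibres $X$ and $Y$.

\subsection{The Hecke correspondence}

Let $\cC^\circ_L$ be the covering of $\cY_L$ which classifies the triples
$(\phi,\lambda,G)$, where $G\subseteq\phi[P]$ is a submodule of rank one
over $A/P$. Let $\psi:\phi\rightarrow\phi'$ be the isogeny with kernel $G$.
The Hecke correspondence is given by the two maps
$$\pi_1(\phi,\lambda,G)=(\phi,\lambda),\qquad
\pi_2(\phi,\lambda,G)=(\phi',\psi\lambda).$$
We need a form of the congruence relation which includes the cusps. It is
well known for the usual models (compare \cite{Ta}), and we give a direct
proof of what will be used.

\begin{lem}
\label{jbound}
Let $E$ be an extension of $F$ with a non-archimedean absolute value which
is trivial on $F$. Let $u:\phi\rightarrow\phi'$ be an isogeny of degree $d$
over $E$. If $|j(\phi)|>1$ and $|j(\phi')|>1$, then
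$|j(\phi')|\leq|j(\phi)|^{r^d}$.
\end{lem}

\begin{proof}
We may assume that $E$ is algebraically closed, and then that
$\phi_T=T+\tau+s\tau^2$ and $\phi'_T=T+\tau+s'\tau^2$, with $s=1/j(\phi)$
and $s'=1/j(\phi')$. Let $\|\cdot\|$ be the Gauss norm on $E[x]$. If
$f=\sum f_ix^i$, and if $h\neq 0$ has no constant term, then
$\|f\circ h\|=\max|f_i|\,\|h\|^i$. Indeed one may rescale so that
$\|h\|=1$, and then the reduction of $h$ is transcendental over the residue
field. Since $\|\phi_T\|=1$, we obtain
$$\|u\|=\|u\circ\phi_T\|=\|\phi'_T\circ u\|\geq\|u\|^r,$$
so that $\|u\|\leq 1$. The leading coefficient $b$ of $u$ satisfies
$s'b^{r^2}=bs^{r^d}$. Therefore $|s|^{r^d}\leq|s'|$.
\end{proof}

\begin{prop}
\label{hecke}
There is a projective $W$-scheme $\cC$, whose generic fibre contains
$\cC^\circ_L$ as an open subscheme, such that $\pi_1$ and $\pi_2$ extend to
morphisms $\cC\rightarrow\cX$ and such that the reduced special fibre is
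the union of two reduced closed subschemes $C_1$ and $C_2$ with the
following properties.
\begin{description}
\item[(i)] We have $\pi_2=\Fr\circ\pi_1$ on $C_1$, and $\pi_1=V\circ\pi_2$
on $C_2$.
\item[(ii)] The set $\pi_1(C_1\cap C_2)$ consists of supersingular points.
\end{description}
\end{prop}

\begin{proof}
Write $\cY=\Spec R$, and let $\cC^\circ=\Spec R'$ be the normalization of
$\cY$ in $\cC^\circ_L$. The line bundle of the universal module $\phi$ is
trivialized by a torsion section, so $\phi_T\in R\{\tau\}$. Take
$\psi(x)=\prod_{y\in G}(x-y)$. The leading coefficient of $\phi_P$ is a
unit, so $\psi$ is a monic element of $R'\{\tau\}$. Right division by
$\psi$ gives $\hat\psi$ and $\phi'_T$ in $R'\{\tau\}$ with
$$\phi_P=\hat\psi\psi,\qquad \psi\phi_T=\phi'_T\psi,$$
since the remainders vanish on the generic fibre. The leading coefficient
of $\phi'_T$ is a unit. Thus $\phi'$ is a Drinfeld module over $R'$, the
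map $\hat\psi:\phi'\rightarrow\phi$ is an isogeny of degree $d$, and
$\psi\lambda$ is a level structure because $P$ is prime to $N$. So $\pi_2$
extends to $\cC^\circ$.

The endomorphism $w:(\phi,\lambda,G)\mapsto(\phi',\psi\lambda,\ker\hat\psi)$
of $\cC^\circ_L$ satisfies $\pi_1w=\pi_2$. As $\cC^\circ$ is normal, it
follows that $w$ extends to $\cC^\circ$. Moreover $w^2=\langle P\rangle$,
so $w$ is an automorphism. Hence $\pi_2:\cC^\circ\rightarrow\cY$ is finite,
as is $\pi_1$.

Let $\cC$ be the normalization of $\cX\times_W\cX$ in $\cC^\circ$. It is
finite over $\cX\times_W\cX$, normal, and flat over $W$. The finiteness of
the two maps on $\cC^\circ$ gives
$$\cC^\circ=\pi_1^{-1}(\cY)=\pi_2^{-1}(\cY).$$
Therefore $\cC\setminus\cC^\circ$ is finite over $W$. The special fibre of
$\cC$ has pure dimension one, so it is the closure of the special fibre
$C^\circ$ of $\cC^\circ$.

The product of the constant terms of $\psi$ and $\hat\psi$ is $P$. Let
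$C_1$ (resp. $C_2$) be the closure of the locus in $C^\circ$ where the
constant term of $\psi$ (resp. $\hat\psi$) vanishes. Then $C_1\cup C_2$ is
the reduced special fibre. At a closed point of $C_1\cap C^\circ$, Lemma
\ref{frob} applied to $\psi$ gives $\pi_2=\Fr\circ\pi_1$. At a closed point
of $C_2\cap C^\circ$, the same lemma applied to $\hat\psi$ gives
$$\Fr(\phi',\psi\lambda)=(\phi,\hat\psi\psi\lambda)
=\langle P\rangle(\phi,\lambda).$$
This proves (i), by density. At a point of $C_1\cap C_2\cap C^\circ$, both
$\psi$ and $\hat\psi$ are scalar multiples of $\tau^d$, so $\phi$ is
supersingular.

It remains to exclude a point $x\in C_1\cap C_2$ outside $\cC^\circ$. The
functions $s_i=1/(j\circ\pi_i)$, for $i=1,2$, belong to the maximal ideal
of the normal domain $\cO_{\cC,x}$. Near $x$ the zero set of each of them
is $\cC\setminus\cC^\circ$, and the points of codimension one in this set
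lie in the generic fibre. Applying Lemma \ref{jbound} at these points, we
find that
$$h=s_1^{r^d}/s_2\in\cO_{\cC,x}.$$
By (i), we have $s_2=s_1^{r^d}$ on $C_1$ and $s_1=s_2^{r^d}$ on $C_2$, and
$s_2$ does not vanish identically on any component of $C_1$ or $C_2$
through $x$. So $h=1$ on $C_1$ and $h=s_2^{r^{2d}-1}$ on $C_2$. This gives
$h(x)=1$ and $h(x)=0$, a contradiction.
\end{proof}

\subsection{Coverings of the generic fibre}

The field $\Ci$ is algebraically closed, its transcendence degree over $F$
is the cardinality of the continuum, and $L$ has this cardinality. We may
therefore fix an $F$-embedding $L\rightarrow\Ci$.

\begin{prop}
\label{generic}
Let $Z$ and $Z'$ be coverings of $\cX\otimes\Ci$. If $\pi_1^*Z$ and
$\pi_2^*Z'$ are isomorphic over $\cC^\circ_L\otimes\Ci$, then $Z$ is split.
\end{prop}

\begin{proof}
Fix $g\in\GL_2(A/N)$. We show that $Z$ is split over the component
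uniformized by $f_1:=f_g$. Let $n$ be the degree of $Z$ over this
component, and let $\widetilde Z=f_1^*Z^{an}$, a covering of $\Omega$.

We first make $\Gamma_B$ act on $\widetilde Z$. The lattice $\Lambda_{z/P}$
contains $\Lambda_z$, with quotient isomorphic to $A/P$. Taking this
quotient as $G$ defines a morphism
$f_0:\Omega\rightarrow(\cC^\circ_L\otimes\Ci)^{an}$, invariant under
$\Gamma\cap\Gamma'$, with $\pi_1f_0=f_1$. The map $f_2:=\pi_2f_0$ is given
by $f_2(z)=f_{g\alpha}(\alpha^{-1}z)$, so it is invariant under $\Gamma'$.
Now $\Gamma$ acts on $f_1^*Z^{an}$ and $\Gamma'$ acts on $f_2^*Z'^{an}$,
through their actions on $\Omega$. Pulling back the given isomorphism by
$f_0$ identifies these two coverings, compatibly with $\Gamma\cap\Gamma'$.
By Theorem \ref{serre} (i), we obtain an action of $\Gamma_B$ on
$\widetilde Z$ which lifts its action on $\Omega$.

We show next that $\widetilde Z$ is split. The covering $Z$ is \'etale at
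the cusps, and the local rings of a rigid curve over $\Ci$ are strictly
henselian. So $Z^{an}$ is split over a neighbourhood of each cusp. By
\S\ref{unif}, $\widetilde Z$ is split over $\Omega_{c}$ for some $c$.
Choose $m\geq 1$ with $P^m\equiv 1$ modulo $N$. Then
$\delta=\diag(P^{-m},P^{m})$ belongs to $\Gamma_B$, and it acts on $\Omega$
by $z\mapsto P^{-2m}z$. Since it also acts on $\widetilde Z$, this covering
is split over
$$\delta^l(\Omega_c)=\Omega_{c|P|^{-2ml}}$$
for every $l\geq 0$. Hence it is split over each of the affinoids $D_{c'}$.
These are connected and form an increasing admissible cover of $\Omega$, so
a section over one of them extends uniquely to $\Omega$. Thus
$\widetilde Z=\Omega\times\Sigma$, where $\Sigma$ is the set of its $n$
sections.

The group $\Gamma_B$ permutes $\Sigma$. Let $\gamma\in\SL_2(A)$. Take a
neighbourhood of the cusp $\gamma\infty$ over which $Z^{an}$ is split, and
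$c$ so large that it contains $f_1(\gamma\Omega_c)$. As $\gamma\Omega_c$ is
connected, the restrictions of the elements of $\Sigma$ to this set are the
pull-backs by $f_1$ of the $n$ local sections of $Z^{an}$. The group
$\gamma U\gamma^{-1}\subseteq\Gamma$ preserves $\gamma\Omega_c$ and leaves
$f_1$ invariant, so it fixes these pull-backs. Therefore it acts trivially
on $\Sigma$. By Lemma \ref{unip}, $\Gamma_B$ acts trivially on $\Sigma$.

In particular the $n$ sections are invariant under $\Gamma$, and they
descend to sections of $Z^{an}$ over $\Gamma\backslash\Omega$. The rigid
space attached to a connected variety is connected \cite[\S 2.3]{Co}. So
every connected component of $Z$ over our component of $\cX\otimes\Ci$ has
degree one.
\end{proof}

\subsection{Coverings of the special fibre}

For a proper $W$-scheme, restriction to the reduced special fibre is an
equivalence between the categories of coverings
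\cite[IX 4.10, X 2.1]{SGA}. We can now prove the analogue of Ihara's
theorem.

\begin{thm}
\label{ihara}
Let $Z_0\rightarrow X_N$ be a connected covering in which every
supersingular point splits completely. Then $Z_0\rightarrow X_N$ is an
isomorphism.
\end{thm}

\begin{proof}
Consider $Z=Z_0\otimes_k\bar k$ as a covering of $X$, empty over the other
components. The Frobenius endomorphism of $Z$ relative to $k$ lies over
$\Phi$. As $Z$ is \'etale over $X$, it induces an isomorphism
$$\iota:Z\rightarrow\Phi^*Z .$$
If $s$ is a supersingular point, both sides have fibre $Z_s$ at $s$. The
points of $Z_s$ are rational over $k$ by assumption, so $\iota$ is the
identity on this fibre.

Put $Z'=V^*Z$, so that $\pi_2^*Z'=(V\pi_2)^*Z$ on $C_1\cup C_2$. We use
Proposition \ref{hecke}. On $C_1$ we have $V\pi_2=\Phi\pi_1$, and $\iota$
gives an isomorphism $\pi_1^*Z\rightarrow\pi_2^*Z'$. On $C_2$ we have
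$V\pi_2=\pi_1$, and the identity gives such an isomorphism. At a point $x$
of $C_1\cap C_2$, the point $s=\pi_1(x)$ is supersingular, so both
isomorphisms are the identity of $Z_s$. They are sections of a finite
\'etale scheme of isomorphisms. Hence they agree on the scheme
$C_1\cap C_2$, and they glue to an isomorphism over $C_1\cup C_2$.

Let $\cZ$ and $\cZ'$ be the coverings of $\cX$ which lift $Z$ and $Z'$.
Since $\cC$ is proper over $W$, the isomorphism just constructed lifts to
an isomorphism $\pi_1^*\cZ\simeq\pi_2^*\cZ'$ over $\cC$. By Proposition
\ref{generic}, $\cZ\otimes\Ci$ is split.

The curve $Z_0$ is connected and has a rational point, so $Z$ is connected.
As $\cZ$ is smooth and proper over $W$, its geometric generic fibre is
connected too \cite[X 1.2]{SGA}. A connected split covering has degree one,
and the theorem follows.
\end{proof}

By class field theory, the abelian case of the theorem reads as follows.

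\begin{cor}
The group $\Pic(X_N)$ is generated by the classes of the supersingular
points.
\end{cor}

\section{Class groups of function fields}

In this section $q=r^2$ and $P=T$, so that $k=\FF_q$. We view $\FF_r(t)$ as
an $A$-algebra in which $T$ maps to $0$, and we consider the Drinfeld
module over this field given by
$$\phi_T=\frac{1}{t}\,\tau+\Big(1-\frac{1}{t}\Big)\tau^2 .$$
We have $\phi_T(1)=1$, so $1$ is a point of order $T-1$. From now on
$N\in A$ is monic with $N(1)=0$ and $N(0)\neq 0$.

\begin{defn}
Let $E_N$ be the field generated over $\bar k(t)$ by $\phi[N]$. We denote
by $K_N$ the union of the totally real extensions of $\FF_q(t)$ contained
in $E_N$. We denote by $G_N$ the group of automorphisms of the $A/N$-module
$\phi[N]$ which fix the point $1$ and have determinant in $\FF_r^*$.
\end{defn}

The order of $G_N$ is $|\SL_2(A/N)|/(r+1)$. Clearly $K_N\subseteq K_{N'}$
if $N$ divides $N'$.

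\subsection{The case of a square constant field}

\begin{prop}
\label{field}
The field $K_N$ is the function field of $X_N$, and its infinite places are
the supersingular points. The extension $K_N/\FF_q(t)$ is Galois with group
$G_N=\Gal(E_N/\bar k(t))$, and it is unramified outside $t=0$ and $t=1$.
\end{prop}

\begin{proof}
Let $\varepsilon=(N/(T-1),0)\in(A/N)^2$, and let $H$ be its stabilizer in
$\GL_2(A/N)$. If $(\phi',\lambda)$ is a Drinfeld module with level
structure over a $\bar k$-scheme, the section $\lambda(\varepsilon)$
vanishes nowhere. So there is a unique trivialization of the line bundle
for which $\lambda(\varepsilon)=1$. Then $\phi'_T(1)=1$, that is
$$\phi'_T=(1-\Delta)\tau+\Delta\tau^2$$
with $\Delta$ a unit. Putting $\Delta=1-1/t$, we see that $Y$ is the scheme
of level structures on $\phi$ with $\lambda(\varepsilon)=1$, over
$\PP^1\setminus\{0,1\}$. It is an $H$-torsor over this curve. By Theorem
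\ref{moduli}, each component of $Y$ is a Galois covering of
$\PP^1\setminus\{0,1\}$, with function field $E_N$ and group $G_N$. The
supersingular points are those where $\Delta=1$, that is $t=\infty$.

Since $T\equiv 1$ modulo $T-1$, the scalar $T$ belongs to $H$. Hence
$t\circ\Phi=t^q$. Moreover $G_N$ commutes with $\Phi$. So the function $t$
and the action of $G_N$ are defined on $X_N$ over $k$. Thus $k(X_N)$ is a
subfield of $E_N$, Galois over $\FF_q(t)$ with group $G_N$, unramified
outside $0$ and $1$, and $\bar k\,k(X_N)=E_N$. It is totally real because
the supersingular points are rational. A larger subfield of $E_N$ is a
constant field extension of $k(X_N)$, so it is not totally real. Therefore
$K_N=k(X_N)$.
\end{proof}

\begin{thm}
\label{gauss}
Let $q$ be a square. For every $N$, the field $K_N$ is a totally real
Galois extension of $\FF_q(t)$, unramified outside $t=0$ and $t=1$, and it
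is simply connected. In particular $\cO_{K_N}$ is a principal ideal domain.
The degree and the genus of $K_N$ tend to infinity with $\deg N$.
\end{thm}

\begin{proof}
By Proposition \ref{field}, an $\infty$-unramified extension of $K_N$
corresponds to a connected covering of $X_N$ in which all supersingular
points split completely. It is trivial by Theorem \ref{ihara}. The degree
of $K_N$ is $|G_N|$, which tends to infinity. Since $K_N$ has at least
$|G_N|$ rational places, so does the genus, by Weil's bound.
\end{proof}

\begin{rema}
The fields $K_N$ are defined in the same way as the maximal real subfields
of cyclotomic fields, with a Drinfeld module of rank two in place of the
multiplicative group. Theorem \ref{gauss} says that these real subfields
have class number one without exception.
\end{rema}

\subsection{Prescribed class groups}

Perret \cite{Pe} showed that every finite abelian group is the class group
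of the ring of $S$-integers of some global function field, for a suitable
set of places $S$. We prove that, for square $q$, one can take the ring of
integers of a totally real extension of $\FF_q(t)$. We first look at the
inertia groups of $K_N$.

\begin{lem}
\label{inertia}
Let $\sigma\in G_N$ belong to the inertia group of a place of $K_N$. Then
$\sigma(x)\in\FF_r^*\,x$ for some $x\in\phi[N]$ whose annihilator is $NA$.
\end{lem}

\begin{proof}
We may assume that the place lies over $t=1$ or $t=0$. In the first case
put $b=1$, and in the second choose $b$ with $b^{r-1}=t$. In both cases
$b^{-1}\phi_Tb$ has coefficients in the valuation ring of the completion of
$\bar k(t)$ at this point, and it reduces to $\tau$. So $b^{-1}\phi_Nb$
reduces to the separable polynomial $N(\tau)$, whose roots form a module
isomorphic to $A/N$. By Hensel's lemma, the integral roots of
$b^{-1}\phi_Nb$ lie in the completion and map bijectively onto this module.
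Let $y$ be a generator of the module of integral roots, and put $x=by$.
Inertia fixes $y$ and multiplies $b$ by an element of $\FF_r^*$.
\end{proof}

\begin{thm}
\label{groups}
Let $q$ be a square and $M$ a finite abelian group. There are infinitely
many totally real extensions $K$ of $\FF_q(t)$, unramified outside $t=0$
and $t=1$, such that $\Pic(\cO_K)\simeq M$.
\end{thm}

\begin{proof}
A cyclic group of order prime to $p$ embeds in $(A/Q)^*$ for infinitely
many irreducible polynomials $Q$. For any irreducible $Q$, the element
$1+Q$ has order $p^e$ modulo $Q^{p^e}$. Hence $M$ embeds in $(A/N_0)^*$ for
some monic $N_0$ prime to $T(T-1)$. Let $N=(T-1)^mN_0$ with $m\geq 1$, and
view $M$ as a group of elements $b\in(A/N)^*$ with $b\equiv 1$ modulo
$T-1$. After choosing a basis of $\phi[N]$, the map
$b\mapsto\diag(b,b^{-1})$ embeds $M$ in $G_N$.

Suppose that $\sigma=\diag(b,b^{-1})$ lies in an inertia group, and let $x$
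be as in Lemma \ref{inertia}. Since $\sigma$ is the identity on
$\phi[T-1]$, which contains a non-zero multiple of $x$, we have
$\sigma(x)=x$. This means that $(b-1)x=0$, so $b=1$. Thus $K_N$ is
$\infty$-unramified over the fixed field $K$ of $M$. By Theorem \ref{gauss}
and Lemma \ref{descent}, $\Pic(\cO_K)\simeq M$. The degree of $K$ tends to
infinity with $m$.
\end{proof}

\subsection{The case of an arbitrary constant field}

We now take as base field $\FF_r(t)$, where $r$ is any prime power.

\begin{thm}
\label{anyq}
Let $r$ be a prime power. Each of the following classes of extensions of
$\FF_r(t)$ contains fields of arbitrarily large genus which are unramified
outside $t=0$ and $t=1$.
\begin{description}
\item[(i)] Galois extensions with constant field $\FF_{r^2}$ and class
number one.
\item[(ii)] Geometric extensions of class number one.
\item[(iii)] Geometric Galois extensions of class number two.
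\end{description}
\end{thm}

\begin{proof}
The group $\cG=\Gal(E_N/\FF_r(t))$ embeds in
$\Aut_A(\phi[N])\times\widehat\ZZ$, where $1\in\widehat\ZZ$ acts on
$\bar k$ by $x\mapsto x^r$. By Proposition \ref{field}, its intersection
with the first factor is $G_N$. Choose a place of $E_N$ over $t=\infty$.
There $\phi_T$ reduces to $\tau^2$, and reduction identifies $\phi[N]$ with
the kernel of $N(\tau^2)$ in $\bar k$. The Frobenius element of this place
is $\omega=(\tau,1)$. Its square $\omega^2=(T,2)$ is central, and $K_N$ is
the fixed field of $\omega^2$. So $K_N$ is Galois over $\FF_r(t)$, and (i)
follows from Theorem \ref{gauss}.

The element $\omega$ induces an involution of $K_N$ which is non-trivial on
$\FF_{r^2}$. Its fixed field $K'$ is geometric over $\FF_r(t)$, and has the
same genus as $K_N$. Since $\omega$ fixes an infinite place, $K_N/K'$ is
not $\infty$-unramified. By Lemma \ref{descent}, $K'$ is simply connected,
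which gives (ii).

For (iii), take $N=a^2-T$, where $a\in A$ is monic and non-constant, with
$a(0)\neq 0$ and $a(1)=1$. By the normal basis theorem, the kernel of
$N(\tau^2)$ is a cyclic $\FF_r[\tau]$-module, hence isomorphic to
$\FF_r[\tau]/(N(\tau^2))$. So in a suitable basis over $A/N$, the matrix of
$\tau$ is
$$\begin{pmatrix}0&T\\1&0\end{pmatrix}.$$
It is not scalar, and its determinant is $-T$. Now $a^{-1}\tau$ has
determinant $-1$ and fixes the point $1$, so it belongs to $G_N$. It
follows that $\zeta=(a,1)$ belongs to $\cG$. This element is central, and
$\zeta^2=\omega^2$. It induces an involution of $K_N$, whose fixed field
$K''$ is a geometric Galois extension of $\FF_r(t)$ with
$K_N=\FF_{r^2}K''$.

The decomposition groups of the infinite places of $K_N$ over $\FF_r(t)$
have order two and are generated by the conjugates of $\omega$. None of
these conjugates agrees with $\zeta$ on $K_N$, because $\zeta$ and
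$\omega^2$ act on $\phi[N]$ by scalars and $\omega$ does not. Hence
$K_N/K''$ is $\infty$-unramified, and $K''$ has class number two by Lemma
\ref{descent}. Its genus is that of $K_N$, which tends to infinity with
$\deg a$.
\end{proof}

\begin{rema}
In a geometric Galois extension all infinite places have the same degree,
and this degree divides the class number. For the fields $K''$ it is equal
to two, because the supersingular points become rational only over
$\FF_{r^2}$. So these fields cannot give class number one, and the weak
Gauss problem remains open when the constant field is not of square order.
\end{rema}

\section{A solvable tower}

Let $q=r^2$, and write $K^{(m)}$ for the field $K_N$ with $N=(T-1)^m$. It
is the largest totally real extension of $\FF_q(t)$ in the splitting field,
over $\bar k(t)$, of the $m$-th iterate of the polynomial
$$\Big(1-\frac{1}{t}\Big)x^{r^2}+\frac{1}{t}\,x^r-x .$$

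\begin{prop}
The fields $K^{(1)}\subset K^{(2)}\subset\cdots$ are totally real Galois
extensions of $\FF_q(t)$ of class number one. The Galois group of $K^{(m)}$
is an extension of $\FF_r^*$ by a $p$-group, of order $(r-1)r^{3m-2}$. The
genus of $K^{(m)}$ is
$$1+r^{2m-2}(r^m-r-1).$$
\end{prop}

\begin{proof}
The first assertion is a case of Theorem \ref{gauss}. The determinant maps
$G_N$ onto $\FF_r^*$. Its kernel consists of matrices which are unipotent
modulo $T-1$, so it is a $p$-group, and the order of $G_N$ was given in
Section 3. Since $\cX$ is smooth and proper, $X_N$ has the same genus as
the compactification of $\Gamma\backslash\Omega$. By \cite[Ch. VII]{Ge2}
this genus is
$$1+\frac{|\SL_2(A/N)|}{r^2-1}\Big(1-\frac{r+1}{r^{\deg N}}\Big),$$
and here $|\SL_2(A/N)|=(r^2-1)r^{3m-2}$.
\end{proof}

In particular the ratio of the genus to the degree is bounded, so that the
tower has bounded root discriminant.

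\begin{exam}
With $\Delta=1-1/t$ we have $\phi_T-1=(\Delta\tau+1)(\tau-1)$. Hence
$K^{(1)}=\FF_q(y)$ with $\Delta=-(y^r-y)^{1-r}$, and the infinite places
are the points $y\in\FF_q\setminus\FF_r$.
\end{exam}

\begin{exam}
For $q=4$ the Galois groups are $2$-groups. The first four layers have
degrees $2$, $16$, $128$, $1024$ over $\FF_4(t)$, and genera $0$, $5$,
$81$, $833$.
\end{exam}

\end{document}
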